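\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Lehmer's Problem for Quadratic Polynomials\\ over Global Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dynamical Lehmer conjecture predicts that a wandering point of degree $d$ has canonical height at least a constant times $1/d$. We prove this up to a factor exponential in the iterated logarithm $\log^*d$, for all non-isotrivial quadratic polynomials over global function fields whose characteristic lies in an explicit set of primes of density one. The factor is eventually smaller than $\log d$, than $\log\log d$, and than every further iterate of the logarithm.

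As a consequence, we obtain a bound of Schinzel--Zassenhaus type: some conjugate of an integral wandering point escapes within $\log_2d+O(\log^*d)$ steps.
\end{abstract}
\tableofcontents

\section{Introduction}

This article establishes the following lower bound for canonical heights. We call an odd prime $p$ \emph{admissible} if no power $p^e$ with $e\ge1$ has the form $(2^a-1)/(2^{a'}-1)$. We write $\log^*x$ for the number of times that $\log_2$ must be applied to $x$ to reach a number $\le1$.

\begin{thm}\label{thm:main}
Let $K$ be a global function field whose characteristic is admissible. Let $\phi\in K[X]$ be a non-isotrivial polynomial of degree $2$. There exists a constant $C>0$ such that every $\alpha\in\overline K$ which is not preperiodic for $\phi$ satisfies
\[\hat h_\phi(\alpha)\ge\frac{C}{d\cdot10^{7\log^*d}},\qquad d:=[K(\alpha):K].\]
\end{thm}

The admissible primes have density one (Lemma \ref{lem:density}). Below $100$, they are the odd primes other than $3,5,7,17,31,73$. The point $\alpha$ need not be separable over $K$. Theorem \ref{thm:main} has the following consequence for escape times.

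\begin{thm}\label{thm:escape}
Let $p$ be admissible, let $c$ be an indeterminate and set $f:=X^2+c$. Extend the absolute value at infinity of $\Fp(c)$ to an algebraic closure. Let $\alpha$ be integral over $\Fp[c]$, of degree $d$ and not preperiodic for $f$. Then some conjugate $\beta$ of $\alpha$ satisfies $|f^n(\beta)|>|c|^{1/2}$ for some
\[n\le\log_2d+24\log^*d+O_p(1).\]
\end{thm}

The iterated preimages of $0$ under $X^2+c$ show that the main terms $1/d$ and $\log_2d$ cannot be improved.

The \emph{dynamical Lehmer conjecture} asserts that $\hat h_\phi(\alpha)\ge C/d$, where $\hat h_\phi$ is the canonical height of Call and Silverman \cite{CS93}. It is stated for number fields in \cite[Conjecture 3.25]{Sil07}, and for $\phi=X^2$ over $\mathbb Q$ it is the problem of Lehmer \cite{Leh33}. Theorem \ref{thm:main} falls short of the conjecture for quadratic polynomials over global function fields in two respects: it contains the factor $10^{7\log^*d}$, and it excludes the characteristics which are not admissible.

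The best general result on Lehmer's original problem is that of Dobrowolski \cite{Dob79}, which loses a factor $(\log d/\log\log d)^3$. Over global function fields the problem has been studied mainly for Drinfeld modules. Denis \cite{Den92} posed it there and proved a bound of Dobrowolski's shape for the Carlitz module; see also Ghioca \cite{Ghi07}. Dobrowolski's method needs an endomorphism which reduces to a Frobenius map. Congruences of this kind are also used over number fields by Habegger and Schmidt \cite{HS24}, who build on Dimitrov \cite{Dim19} to obtain bounds of order $d^{-2}$ for certain unicritical polynomials, and by Mello \cite{Mel26}. No iterate of a quadratic polynomial in odd characteristic satisfies such a congruence. For general non-isotrivial maps over function fields, Benedetto \cite{Ben05} and M.~Baker \cite{Bak09} proved that wandering points have positive height, and Baker proved a gap over each fixed field. We know of no earlier bound of the form $d^{-1-o(1)}$ for the polynomials of Theorem \ref{thm:main}.

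The proof is organised as follows. Using preperiodic factors, we turn the minimal polynomial of $\alpha$ into a rational function $R=1+\gamma X^{-D}+\cdots$ with $\gamma\in\Fp[c]$, where $D$ cannot be increased further by these factors. We then show, working only at the infinite place, that such a leading term forces zeros or poles of $R$ off the Julia set.

Section 2 describes the binary tree spanned by the Julia set. It attaches to $R-1$ a weight on each edge, beginning with the degree of $\gamma$. By Jensen's formula, the mean weight can decrease down the tree only through poles off the Julia set.

In characteristic $p$, large weights can also be absorbed by zeros and poles on the Julia set whose multiplicities are powers of $p$. Section 3 identifies the terms of $R-1$ which do this, and divides them out. A count of zeros of a derivative, as in the proof of the $abc$ theorem for polynomials \cite{Mas84}, shows that each division costs at most half of the weight.

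Section 4 uses linear forms in logarithms to show that occasions for such divisions are very rare. Section 5 deduces that a constant factor is lost only $O(\log^*D)$ times. Section 6 constructs $R$ and completes the proofs of both theorems.

\section{The Julia Tree}

Let $p$ be an odd prime and $f=X^2+c$. Set $F:=\Fp((1/\lambda))$, where $\lambda^2=-c$, and let $\Omega$ be an algebraic closure of $F$. We denote by $\deg$ the negative of the valuation of $\Omega$, normalised by $\deg\lambda=1$. Thus $\deg c=2$. The Green function of $f$ is
\[g(x):=\lim_{n\to\infty}2^{-n}\max\big(0,\deg f^n(x)\big).\]
We have $g(x)=\deg x$ if $\deg x>1$, and $g(x)\le1$ otherwise. The \emph{Julia set} $J:=\{x\in\Omega:g(x)=0\}$ contains all preperiodic points.

Since $f(\lambda y)=\lambda^2(y^2-1)$, each of the two discs $\{\deg(x\mp\lambda)<1\}$ is mapped by $f$ bijectively onto $\{\deg x<2\}$, and degrees of differences are raised by $1$. Outside these discs $\deg f(x)\ge2$. It follows by induction and Hensel's lemma that $\{\deg f^n(x)\le1\}$ is the disjoint union of $2^n$ discs
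\[B_w=\{x:\deg(x-a_w)\le1-n\},\qquad a_w\in F,\quad f^n(a_w)=0.\]
In particular $J\subset F$. We call the indices $w$ the \emph{vertices of level $n$}. The vertex of level $0$ is the \emph{root}. We set $B_w^\circ:=\{\deg(x-a_w)<2-n\}$ if $n\ge1$, and $B_w^\circ:=\Omega$ for the root.

The reduction $y$ of $f^n(X)/\lambda$ is a coordinate on the residue line of $B_w$. The two \emph{children} $w\eps$ of $w$, for $\eps=\pm1$, are labelled so that $B^\circ_{w\eps}$ is the residue class $y=\eps$. Given numbers $x_\eps$, we abbreviate $\langle x_\eps\rangle:=(x_{1}+x_{-1})/2$. We also write $x^+:=\max(x,0)$.

A point $z\in B_w^\circ$ is \emph{attached to $w$} if it lies in neither of the $B^\circ_{w\eps}$. Applying $f^n$, we see that such a point satisfies
\[2^ng(z)=1+t(z),\qquad\text{where } t(z):=\big(\deg(z-a_w)+n-1\big)^+.\]

\begin{dfn}
Let $w$ have level $n$. Let $t$ range over $[0,1]$, or over $[0,\infty)$ if $w$ is the root. For $\Theta=\theta\prod_z(X-z)^{\ord_z\Theta}\in\Omega(X)^\times$ we set
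\[U_\Theta(t):=-\deg\theta-\sum_z\ord_z(\Theta)\max\big(\deg(z-a_w),1-n+t\big).\]
This is the Gauss valuation of $\Theta$ on the disc $\{\deg(x-a_w)\le1-n+t\}$. It is continuous and piecewise affine in $t$. The \emph{weight} of $\Theta$ is the piecewise constant function
\[W_\Theta(t):=(1+t)U_\Theta'(t)-U_\Theta(t).\]
The \emph{lower germ} of $\Theta$ at $w$ is the pair $(U_\Theta(0),W_\Theta(0+))$. If $n\ge1$, its \emph{upper germ} at $w$ is $(U_\Theta(1),W_\Theta(1-))$.
\end{dfn}

A germ determines $U_\Theta$ near the corresponding end of the interval. If $t_1<t_2$ are interior points and not break points, the definition gives
\begin{equation}\label{eq:jump}
W_\Theta(t_1)=W_\Theta(t_2)+\sum_{t_1<t(z)<t_2}\ord_z(\Theta)\,(1+t(z)),
\end{equation}
where $z$ runs over points attached to $w$. Since $W_\Theta/(1+t)^2$ is the derivative of $U_\Theta/(1+t)$, we also have
\begin{equation}\label{eq:mean}
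U_\Theta(1)-2U_\Theta(0)=\int_0^1W_\Theta(t)\,\frac{2\,dt}{(1+t)^2},
\end{equation}
and the measure in this integral has total mass $1$.

Suppose that $\Theta$ has coefficients in an unramified extension of $F$. Then $v:=U_\Theta(0)$ is an integer, and we write $\overline\Theta\in\overline{\mathbb F}_p(y)^\times$ for the reduction of $\lambda^v\Theta$ on $B_w$. It lies in $\Fp(y)$ if $\Theta\in F(X)$. Its order at a finite point is the sum of the orders of $\Theta$ in the corresponding residue class. Hence
\begin{equation}\label{eq:germs}
\begin{array}{l}
\text{the lower germ at $w$ is }(v,\ \ord_\infty\overline\Theta-v),\\
\text{the upper germ at $w\eps$ is }(v,\ -2\ord_\eps\overline\Theta-v).
\end{array}
\end{equation}

The next lemma is a form of Jensen's formula on the Berkovich line \cite{BR10}.

\begin{lem}\label{lem:jensen}
Let $W$ and $W'$ be the upper and lower weights of $\Theta$ at $w$, and let $W_\eps$ be its upper weight at $w\eps$. With $z$ running over the points attached to $w$, we have
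\[\langle W_\eps\rangle=W'+\sum_{t(z)=0}\ord_z(\Theta)=W+\sum_z\ord_z(\Theta)\,(1+t(z)).\]
For the root only the first equality is asserted.
\end{lem}
\begin{proof}
The first equality follows from (\ref{eq:germs}), since the divisor of $\overline\Theta$ has degree zero. The second then follows from (\ref{eq:jump}).
\end{proof}

\begin{dfn}
Let $R\in F(X)^\times$ and let $w$ have level $n$. We set
\[\Lambda(w):=2^n\sum_{z\in B_w^\circ}|\ord_zR|\,g(z),\]
and we let $b=b(w)$ be the part of this sum coming from points attached to $w$.
\end{dfn}

We have $\Lambda(w)=b(w)+\langle\Lambda(w\eps)\rangle$. Moreover, $b(w)$ is at least the number of zeros and poles of $R$ attached to $w$, counted with multiplicity. In particular, either $b(w)=0$ or $b(w)\ge1$.

\section{Special Germs}

From now on $R\in F(X)^\times$ is different from $1$. \emph{By the germs and weights of $R$ we always mean those of $R-1$}, and we write $U=U_{R-1}$. Since $R-1$ and $R$ have the same poles, (\ref{eq:jump}) shows that
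\begin{equation}\label{eq:monotone}
W_{R-1}(t_1)\ge W_{R-1}(t_2)-b\qquad\text{for }t_1<t_2.
\end{equation}
Our task in this section is to follow a germ one level down the tree while keeping $U$ positive. The letter $q$ always denotes a power of $p$, possibly $1$. We first determine how $U$ can reach zero.

\begin{lem}\label{lem:positive}
Assume that $U$ is positive at $t=1$, or for large $t$ if $w$ is the root. Assume that $b=0$, or that all weights of $R$ on the interval of $w$ exceed $2b$. Then $U(t)>0$ for all $t>0$. If $U(0)=0$, then $R$ reduces on $B_w$ to $\big((y-1)/(y+1)\big)^j$ for some $j\neq0$, and its lower germ is $(0,q)$, where $q$ is the $p$-part of $j$.
\end{lem}
\begin{proof}
Suppose that $U$ has a zero, and let $t_0$ be the largest one. It is rational, and $\sigma:=U'(t_0+)\ge1$. The weight just above $t_0$ is $(1+t_0)\sigma$. On the disc belonging to $t_0$, the function $R$ reduces to a non-constant function $\overline R$ such that $\overline R-1$ has a zero of order $\sigma$ at infinity. So $\overline R$ has at least $\sigma$ zeros and at least $\sigma$ poles, all finite.

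If $t_0>0$, the residue class of $a_w$ is not both a zero and a pole of $\overline R$. Hence $R$ has at least $\sigma$ zeros or poles $z$ attached to $w$ with $t(z)=t_0$. Thus $0<(1+t_0)\sigma\le b$, contrary to our assumption.

So $t_0=0$. Write $\overline R=\rho^q$ with $d\rho\ne0$, and let $s$ be the number of distinct zeros and poles of $\rho$ other than $\pm1$. Then $qs\le b$. The form $d\rho/\rho$ has at most $s+2$ poles, all simple, and has order at least $\sigma/q-1$ at infinity. Its divisor has degree $-2$, so $\sigma\le q(s+1)$. If $s\ge1$ this gives $0<\sigma\le2b$, which is excluded. Hence $s=0$. As $\overline R(\infty)=1$, the assertions follow.
\end{proof}

Let $x_0\in F$ be the fixed point of $f$ with $\deg(x_0-\lambda)<1$. For $N\ge0$ we set
\[S_N:=\frac{f^N-x_0}{f^N+x_0},\qquad E_N:=\frac{\lambda}{f^N}.\]
The zeros and poles of $S_N$ are preperiodic. At a vertex of level $n\le N$, the valuation of $E_N^q$ is the affine function
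\[\ell_{q,N}(t):=q\big(2^{N-n}(1+t)-1\big),\]
whose weight is $q$. Wherever $\ell_{q,N}>0$, we have for every integer $m$ prime to $p$
\begin{equation}\label{eq:S}
S_N^{mq}-1=-2mE_N^q+(\text{a function of larger valuation}).
\end{equation}

\begin{dfn}\mbox{}
\begin{enumerate}
\item[(a)] A \emph{modification} of $R$ is a product of $R$ with finitely many integral powers of the $S_N$. It has the same numbers $b(w)$ and $\Lambda(w)$ as $R$.
\item[(b)] An integer is \emph{resonant} if it has the form $q(2^a-1)$ with $a\ge1$.
\item[(c)] A germ at a vertex of level $n$ is \emph{special} if it is the germ of some $\ell_{q,N}$ with $N\ge n$. Explicitly, it has the form $(q(2^a-1),q)$, where $a\ge1$ for an upper germ and $a\ge0$ for a lower germ.
\end{enumerate}
\end{dfn}

\emph{For the rest of this section we assume that $p$ is admissible.} This means exactly that a resonant integer determines $q$ and $a$.

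\begin{prop}\label{prop:edge}
Let $R$ have a non-special upper germ $(v,W)$ at $w$, with $v>0$ and $b\le W/100$. Then there exists a modification $R'$ with the following properties.
\begin{enumerate}
\item[(a)] Its lower germ $(v',W')$ at $w$ is not special, and
\[v'>0,\qquad W'\ge W-2b,\qquad W-2b\le v-2v'\le W'+2b.\]
\item[(b)] Its upper germ at $w$ is either $(v,W)$, or that of a function $\ell=\ell_{q,N}$ such that $\ell<U$ just below $t=1$, and $v-b\le\ell(1)\le v$, and $q\ge W-b$.
\end{enumerate}
\end{prop}
\begin{proof}
We start with $R'=R$ and modify $R'$ repeatedly, preserving (b). By (b) and (\ref{eq:monotone}), all weights of $R'$ are at least $W-2b$, so Lemma \ref{lem:positive} applies. The last two assertions displayed in (a) follow from (b), (\ref{eq:monotone}) and (\ref{eq:mean}). In particular $0\le v'\le v/2$. If the lower germ is not special, then $v'>0$ by Lemma \ref{lem:positive}, and we stop.

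Suppose that the lower germ is that of $\ell=\ell_{q,N}$. Then the reduction of $(R'-1)/E_N^q$ has a value in $\Fp^\times$ at infinity. Choose $m$ so that $2m$ represents this value, and replace $R'$ by $R'S_N^{mq}$. If $v'=0$, we take $mq=-j$ with $j$ as in Lemma \ref{lem:positive}, so that $v'>0$ afterwards. By (\ref{eq:S}), the new function $U_{R'-1}$ exceeds $\ell$ for small $t>0$. Hence the successive functions $\ell$ increase strictly just above $t=0$. Only finitely many satisfy $0<\ell(0)\le v/2$, so the process ends.

It remains to check that a step preserves (b). The old upper germ is not that of $\ell$, since it is non-special or belongs to an earlier function. If $\ell$ exceeds the old $U_{R'-1}$ just below $t=1$, the upper germ is unchanged. Otherwise it becomes that of $\ell$.

The first time the latter happens, (\ref{eq:monotone}) gives $q\ge W-b$, and (\ref{eq:mean}) gives $v\le2\ell(0)+q+b=\ell(1)+b$. So (b) holds. Suppose that it happens a second time, with a function $\tilde\ell$ of weight $\tilde q$. Then $\tilde\ell(0)\ge\ell(0)$ and $\tilde\ell(1)\le\ell(1)$ and $\tilde\ell\ne\ell$. Therefore $\tilde q=\tilde\ell(1)-2\tilde\ell(0)<q$, and so $\tilde q\le q/3$. But (\ref{eq:monotone}) gives $\tilde q\ge q-b\ge98q/99$, a contradiction.
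\end{proof}

We now pass from a vertex to its children. Let $R'$ have a non-special lower germ $(v',W')$ at $w$ with $v'>0$, and let $(v',W_\eps)$ be its upper germ at $w\eps$. By Lemma \ref{lem:jensen},
\begin{equation}\label{eq:split}
\langle W_\eps\rangle\ge W'-b.
\end{equation}
We define modifications $R_\eps$ of $R'$ whose upper germs $(v',W_\eps^*)$ at $w\eps$ are not special. If $(v',W_\eps)$ is not special, we set $R_\eps:=R'$.

Suppose that at least one of the two germs is special. Write $v'=q(2^a-1)$, let $n$ be the level of $w$, and set $N:=n+a$ and
\[\Psi:=(R'-1)/E_N^q.\]
This function has valuation $0$ on $B_w$. By (\ref{eq:germs}), its reduction $\overline\Psi\in\Fp(y)$ satisfies
\begin{equation}\label{eq:psi}
\ord_\infty\overline\Psi=W'-q,\qquad W_\eps=q-2\ord_\eps\overline\Psi.
\end{equation}
Since the lower germ is not special, $W'\ne q$. So $\overline\Psi$ is not constant; we denote its degree as a map by $\delta(\overline\Psi)$.

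The germ at $w\eps$ is special exactly when $\overline\Psi(\eps)\in\Fp^\times$. In this case we choose $m$ with $2m\equiv\overline\Psi(\eps)$ and set $R_\eps:=R'S_N^{mq}$. By (\ref{eq:S}), this replaces $\overline\Psi$ by $\overline\Psi-\overline\Psi(\eps)$. For both children we obtain
\begin{equation}\label{eq:star}
W_\eps^*=q-2\tau_\eps,\qquad
\tau_\eps:=\begin{cases}\ord_\eps\big(\overline\Psi-\overline\Psi(\eps)\big)&\text{if }\overline\Psi(\eps)\ne\infty,\\ \ord_\eps\overline\Psi&\text{otherwise.}\end{cases}
\end{equation}
Here $0\ne\tau_\eps\le\delta(\overline\Psi)$. By admissibility, the new germs are indeed not special.

\begin{prop}\label{prop:vertex}
If $W'>2b$, then $\langle(W_\eps^*)^+\rangle\ge W'/2-2b$.
\end{prop}
\begin{proof}
If neither germ $(v',W_\eps)$ is special, this follows from (\ref{eq:split}). Otherwise, set $x:=W'-q\ne0$.

Assume first that $x>0$. Then $\overline\Psi$ has at least $x$ poles, and at most $b$ of them lie outside $\{\pm1\}$. One of the points $\pm1$ belongs to a special germ and is not a pole; let $\eps$ be the other. If $\eps$ is a pole, then $-\tau_\eps\ge x-b$. If not, then both $x$ and $\tau_\eps$ are at most $\delta(\overline\Psi)\le b$. In both cases $W_\eps^*\ge W'-3b$, which suffices.

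Assume now that $x<0$. Write $\overline\Psi=\psi^Q$, where $Q$ is a power of $p$ and $d\psi\ne0$. Then $Q$ divides $x$ and both $\tau_\eps$. Since $Q\le|x|<q$, it divides $q$ and $W'$ as well. The form $d\psi$ has order at least $x/Q-1$ at infinity and at least $\tau_\eps/Q-1$ at $\eps$. Its other poles have total order at most $2b/Q$. Its divisor has degree $-2$, so
\[x+\tau_1+\tau_{-1}\le Q+2b,\qquad\text{that is,}\qquad\langle W_\eps^*\rangle\ge W'-Q-2b.\]
This suffices if $W'\ge2Q$. If $W'=Q$, it shows that $\langle W_\eps^*\rangle>-Q$. By (\ref{eq:star}), both $W_\eps^*$ are odd multiples of $Q$. So one of them is at least $Q=W'$.
\end{proof}

\section{Coincidences of Resonant Integers}

We first justify the remark on admissible primes made in the introduction.

\begin{lem}\label{lem:density}
An odd prime $p$ is admissible if the order of $2$ modulo $p$ is not a prime power. The primes with this property have density one.
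\end{lem}
\begin{proof}
If $p^e=(2^a-1)/(2^{a'}-1)$ with $e\ge1$, then $a'$ is a proper divisor of $a$. Choose a prime power $j$ dividing $a$ but not $a'$. The value at $2$ of the $j$-th cyclotomic polynomial exceeds $1$ and divides $p^e$. So the order of $2$ modulo $p$ divides $j$.

An odd prime $l$ divides this order if $p\equiv1\bmod l$ and $2$ is not an $l$-th power modulo $p$. The fields $\mathbb Q(\zeta_l,2^{1/l})$ are linearly disjoint. By Chebotarev's theorem these conditions are therefore independent, of density $1/l$. As $\sum1/l$ diverges, a set of primes $p$ of density one satisfies at least two of them.
\end{proof}

We use the following case of the theorem of A.~Baker and W\"ustholz \cite{BW93}. Let $\xi_1,\xi_2,\xi_3$ be positive rational numbers whose numerators and denominators are at most $A_1,A_2,A_3\ge3$, respectively. Let $m_1,m_2,m_3$ be integers of absolute value at most $B\ge3$. Then $\prod\xi_i^{m_i}$ either equals $1$, or differs from $1$ by at least $\exp(-C_0\log B\prod\log A_i)$, where $C_0$ is absolute.

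Consequently, there exists $C_1=C_1(p)\ge5$ with the following property. Let $B\ge3$ and $s\ge1$, let $m,j$ be integers with $|m|,|j|\le3B$, and let $\xi>0$ be rational with numerator and denominator at most $2^s$. Then
\begin{equation}\label{eq:baker}
|p^m2^j\xi-1|\le2^{-C_1s\log B}\quad\Longrightarrow\quad p^m2^j\xi=1.
\end{equation}
We set $\eta(B):=2^{-1-(2C_1\log B)^3}$.

\begin{prop}\label{prop:coincide}
Let $p$ be admissible and $B\ge3$. Let $m,k,k',a,a'$ be integers with $|m|\le B$ and $0\le k<k'\le B$ and $1\le a,a'\le B$. Assume that
\[\left|\frac{p^m2^k(2^a-1)}{2^{k'}(2^{a'}-1)}-1\right|\le2\eta(B).\]
Then $m=0$. Moreover, $k+a=k'+a'$ if $a'\ge2$, and $k+a=k'$ if $a'=1$.
\end{prop}
\begin{proof}
Set $s_i:=(2C_1\log B)^i$. For some $i\in\{0,1,2\}$, the interval $(s_i,s_{i+1}]$ contains neither $a$ nor $a'$. In the given quotient, replace $2^a-1$ by $2^a$ if $a>s_{i+1}$, and do the same for $a'$. The resulting number differs from $1$ by at most $2^{3-s_{i+1}}\le2^{-C_1s_i\log B}$. By (\ref{eq:baker}) it equals $1$.

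If no factor was replaced, comparing powers of $2$ gives $k=k'$. If only $2^{a'}-1$ was replaced, it gives $k=k'+a'$. Both are impossible. If both factors were replaced, then $a'\ge2$ and $m=0$ and $k+a=k'+a'$. If only $2^a-1$ was replaced, then $k+a=k'$ and $p^m=2^{a'}-1$. By admissibility, this forces $m=0$ and $a'=1$.
\end{proof}

\section{The Local Inequality}

Let $p$ be admissible. In this section we show that a non-special germ of positive weight forces $\Lambda$ to be large. The outcome is Theorem \ref{thm:local}.

\begin{dfn}
A \emph{state} is a pair $(R,w)$ such that $w$ has level at least $1$, and the upper germ $(v,W)$ of $R$ at $w$ is not special and has $v>0$. For $r>0$, we let $\kappa(r)$ be the largest number in $[0,1]$ such that $\Lambda(w)\ge\kappa(r)W$ for all states with $v\le rW$.
\end{dfn}

The function $\kappa$ is non-increasing. Consider a state with $W>0$ and $b\le W/100$. Proposition \ref{prop:edge} provides $R'$, and the construction after it provides two states $(R_\eps,w\eps)$. We keep the notation $v',W',W_\eps,W_\eps^*$ used there. Propositions \ref{prop:edge} and \ref{prop:vertex} and (\ref{eq:split}) give
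\begin{gather}
W\le\langle W_\eps\rangle+3b,\label{eq:noloss}\\
W\le2\langle(W_\eps^*)^+\rangle+6b,\label{eq:loss}\\
\max_\eps W_\eps^*\ge W'/2-2b\ge W/2-3b.\label{eq:max}
\end{gather}

\begin{lem}\label{lem:base}
We have $\kappa(r)>0$ for all $r$.
\end{lem}
\begin{proof}
If $b\le W/100$, then $v>W-2b\ge W/2$ by Proposition \ref{prop:edge}. Hence $\kappa(1/2)\ge1/100$.

Let $r\ge1$, and consider a state with $v\le rW$ and $b\le W/(100r)$. Then $v'\le(r-0.98)W/2$. By (\ref{eq:max}), some child has $W_\eps^*\ge(1-0.06/r)W/2$, and so $v'\le(r-\frac12)W_\eps^*$. Since $\Lambda(w)\ge\Lambda(w\eps)/2$, we conclude that
\[\kappa(r)\ge\min\Big(\frac1{100r},\ \frac{\kappa(r-\frac12)}8\Big).\]
The lemma follows by induction.
\end{proof}

\begin{prop}\label{prop:recursion}
Let $r\ge1$. Set $B:=\log_2(100r)$ and $r':=8B/\eta(B)$. Then $\kappa(r)\ge\kappa(r')/2400$.
\end{prop}
\begin{proof}
Fix a state $(R_0,w_0)$ with upper germ $(v_0,W_0)$, where $v_0\le rW_0$. Let $n_0+1$ be the level of $w_0$. For $w_0$ and its descendants $w$, we set $k:=\operatorname{level}(w)-n_0\ge1$ and
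\[M(w):=A\Lambda(w)+\mu,\qquad\text{where } A:=100/\kappa(r'),\quad\mu:=W_0/24.\]
Then
\begin{equation}\label{eq:M}
M(w)\ge100\,b(w)+\langle M(w\eps)\rangle.
\end{equation}
We will show that $W_0\le12M(w_0)$. This gives $W_0\le24A\Lambda(w_0)$, as required.

\smallskip
\emph{Step 1: the possible resonances.}
Let $\mathcal S$ be the set of triples $(k,q,a)$ with $k\ge0$, $a\ge1$, $q>\mu/2$ and
\[(1-\eta(B))\,v_0\le2^kq(2^a-1)\le v_0.\]
Such a triple has $2^k(2^a-1)<48r$. Hence $k,a\le B$, and any two values of $q$ differ by a factor less than $48r$. If $\mathcal S$ is empty, set $k_1:=0$. Otherwise choose $(k_1,q_1,a_1)\in\mathcal S$ with $k_1$ maximal.

Suppose that $k_1\ge1$. By Proposition \ref{prop:coincide}, there is an integer $N\ge n_0+k_1$ such that
\begin{equation}\label{eq:unique}
(k,q,a)\in\mathcal S,\quad k<k_1\qquad\Longrightarrow\qquad q=q_1,\quad n_0+k+a=N.
\end{equation}
So all resonances before the last belong to the single function $\ell:=\ell_{q_1,N}$.

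\smallskip
\emph{Step 2: an auxiliary weight.}
A path may meet $\ell$ many times, and we cannot afford to use (\ref{eq:loss}) at each meeting. We therefore fix $\zeta\in\overline{\mathbb F}_p\smallsetminus\Fp$. For a function $R$ and a vertex $w$ with $k\le k_1$, we let $\Pi(R,w)$ be the upper weight $W_\Theta(1-)$ at $w$ of
\[\Theta:=(R-1)(1+\zeta\Psi)^2,\qquad\Psi:=(R-1)/E_N^{q_1}.\]
Since $\Psi\in F(X)$ and $\zeta\notin\Fp$, we have $U_\Theta=U+2\min(0,U-\ell)$ near $t=1$. So if $W$ is the upper weight of $R$, then
\begin{equation}\label{eq:Pi}
\Pi(R,w)=\begin{cases}W&\text{if }U\ge\ell\text{ just below }t=1,\\3W-2q_1&\text{otherwise.}\end{cases}
\end{equation}
In particular $\Pi\le3W^+$.

The finite poles of $\Theta$ are those of $R$, with three times the order. Suppose that $U(0)=\ell(0)$ and that $\overline\Psi$ is not constant. Then $\overline\Psi$ takes the value $-1/\zeta$ exactly $\delta(\overline\Psi)$ times, counted with multiplicity, and never at $\pm1$ or $\infty$. This gives at least $2\delta(\overline\Psi)$ zeros of $\Theta$ attached to $w$. Lemma \ref{lem:jensen} yields
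\begin{equation}\label{eq:PiJensen}
\Pi(R,w)\le\langle\Pi(R,w\eps)\rangle+3b-2\delta(\overline\Psi).
\end{equation}
Without its last term, this inequality holds in all cases.

\smallskip
\emph{Step 3: the assertions.}
Call a pair $(R,w)$ \emph{relevant} if $R$ is a modification of $R_0$, if $w$ is $w_0$ or a descendant, and if the upper germ $(v,W)$ satisfies both of the following conditions:
\begin{itemize}
\item $(1-8/r')^{k-1}v_0\le2^{k-1}v\le v_0$;
\item $W\le\mu$, or the germ is not special.
\end{itemize}
We prove the following for all relevant pairs, by descending induction on $k$.
\begin{enumerate}
\item[(i)] If $k>k_1$, then $W\le M(w)$.
\item[(ii)] If $k=k_1$, then $W\le2M(w)$.
\item[(iii)] If $k\le k_1$, then $\Pi(R,w)\le6M(w)$.
\item[(iv)] In every case, $W\le12M(w)$.
\end{enumerate}
All four are clear if $W\le M(w)$, so we assume that $W>M(w)$. Then $W>\mu$ and $b\le W/100$. Thus $(R,w)$ is a state, and $R'$ and the $R_\eps$ are defined.

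We claim that $W'<4v/r'$. Otherwise (\ref{eq:max}) gives a child with $W_\eps^*\ge W'/4\ge v'/r'$. Then $\Lambda(w)\ge\kappa(r')W'/8\ge\kappa(r')W/16$, contradicting $W>M(w)$.

It follows that $\mu<W\le2W'\le v$, so $2^{k-1}\le24r$ and $k\le B$. In particular, the assertions hold for $k>B$, which starts the induction. Proposition \ref{prop:edge}(a) also gives
\[0\le v-2v'\le2W'\le8v/r'.\]
Therefore both pairs $(R_\eps,w\eps)$ are relevant. Since $(1-8/r')^k\ge1-\eta(B)$, one of the following two cases holds.
\begin{enumerate}
\item[(A)] Both pairs $(R',w\eps)$ are relevant.
\item[(B)] One of the germs $(v',W_\eps)$ is special, and $v'=q(2^a-1)$ with $(k,q,a)\in\mathcal S$.
\end{enumerate}

\emph{Step 4: the induction.}
If $k>k_1$, we are in case (A), and (i) follows from (\ref{eq:noloss}) and (\ref{eq:M}). If $k=k_1$, we apply (i) to the pairs $(R_\eps,w\eps)$ and obtain (ii) from (\ref{eq:loss}) and (\ref{eq:M}). For $k\ge k_1$, the remaining assertions follow from these. So let $k<k_1$.

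We first show that $\Pi(R,w)\le\Pi(R',w)+b$. This is clear if $R$ and $R'$ have the same upper germ. Otherwise, by Proposition \ref{prop:edge}(b), the upper germ of $R'$ is $(q(2^a-1),q)$, with $q\ge W-b>\mu/2$ and
\[(1-8/r')\,v\le v-b\le q(2^a-1)\le v.\]
Hence $(k-1,q,a)\in\mathcal S$, and by (\ref{eq:unique}) this germ is that of $\ell$. Moreover $U>\ell$ just below $t=1$. So (\ref{eq:Pi}) gives $\Pi(R,w)=W\le q+b=\Pi(R',w)+b$.

In case (A), assertion (iii) now follows from (\ref{eq:PiJensen}) for $R'$, without its last term, and (\ref{eq:M}). Assertion (iv) follows from (\ref{eq:noloss}) and (\ref{eq:M}).

In case (B), (\ref{eq:unique}) shows that the function $\Psi$ of Step 2, formed with $R'$, is the one in (\ref{eq:psi}). At a child with a special germ, passing from $R'$ to $R_\eps$ changes $\Pi$ from $q_1$ to $q_1-2\tau_\eps\ge q_1-2\delta(\overline\Psi)$. At any other child nothing changes. The last term of (\ref{eq:PiJensen}) absorbs this loss, so
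\[\Pi(R,w)\le\langle\Pi(R_\eps,w\eps)\rangle+4b\le6\langle M(w\eps)\rangle+4b\le6M(w).\]
This is (iii). Next, $\Pi(R_\eps,w\eps)=W_\eps^*$ if $\tau_\eps>0$. If $\tau_\eps<0$, then $W_\eps^*>q_1$ and $\Pi(R_\eps,w\eps)=3W_\eps^*-2q_1>W_\eps^*$. In both cases, (iii) for the child gives $(W_\eps^*)^+\le6M(w\eps)$. Now (\ref{eq:loss}) and (\ref{eq:M}) give (iv).

Applying (iv) to $(R_0,w_0)$ completes the proof.
\end{proof}

\begin{cor}\label{cor:kappa}
There exists $C_2=C_2(p)>0$ such that $\kappa(r)\ge C_2\,10^{-7\log^*r}$ for all $r\ge1$.
\end{cor}
\begin{proof}
We have $\log r'=O_p\big((\log\log r)^3\big)$ as $r\to\infty$. Hence there exists $r_0\ge2$ such that $(r')'\le\log_2r$ for $r\ge r_0$. For these $r$, two applications of Proposition \ref{prop:recursion} give
\[\kappa(r)\ge2400^{-2}\kappa(\log_2r)\ge10^{-7}\kappa(\log_2r).\]
We may take $C_2:=\kappa(r_0)$, which is positive by Lemma \ref{lem:base}.
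\end{proof}

We will also meet germs of weight zero.

\begin{lem}\label{lem:zero}
Let $R$ have a non-special lower germ $(v',W')$ at $w$ with $0<v'\le D$. Assume that $W'>0$, or that $W'=0$ and the odd part of $v'$ is not resonant. Then $\Lambda(w)\ge\kappa(D)/2$.
\end{lem}
\begin{proof}
We may assume that $b(w)=0$, since otherwise $\Lambda(w)\ge1$. Weights are integers, so it suffices to find a state of positive weight with first coordinate $v'$ at a child of $w$. If $W'>0$, Proposition \ref{prop:vertex} provides one.

For $W'=0$ we use induction on $v'$. Resonant integers are odd, so $v'$ is not resonant, and neither upper germ $(v',W_\eps)$ is special. By (\ref{eq:split}), we are done unless both $W_\eps$ vanish. In that case we show that $\Lambda(w\eps)\ge\kappa(D)/2$ for both $\eps$. This is clear if $b(w\eps)\ne0$. Otherwise Proposition \ref{prop:edge} gives a modification with a non-special lower germ $(v'',W'')$ at $w\eps$, where $v''>0$ and $0\le v'-2v''\le W''$. If $W''>0$, the first case applies. If $W''=0$, then $v''=v'/2$ and the induction hypothesis applies.
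\end{proof}

\begin{thm}\label{thm:local}
Let $R$ be a rational function over $\Fp((1/c))$ with expansion $1+\gamma X^{-D}+O(X^{-D-1})$ at infinity, where $D\ge1$. Assume that $\deg\gamma>0$, or that $\deg\gamma=0$ and the odd part of $D$ is not resonant. Then
\[\sum_{z\in\Omega}|\ord_zR|\,g(z)\ge\kappa(D)/2.\]
\end{thm}
\begin{proof}
The sum is $\Lambda(w)$ for the root $w$, and we may assume that $b(w)=0$. For large $t$ we have $U(t)=D(1+t)-\deg\gamma$, so the weight is $\deg\gamma$. By (\ref{eq:monotone}), all weights on $(0,\infty)$ are at least $\deg\gamma\ge0$. Each is a difference of degrees of coefficients of the numerator and denominator of $R-1$. These coefficients lie in $\Fp((1/c))$, so all the weights are even.

Special germs have odd weight. Hence the lower germ $(v',W')$ at the root is not special, and $v'>0$ by Lemma \ref{lem:positive}. The function $U(t)/(1+t)$ is non-decreasing with limit $D$, so $v'\le D$. If $W'=0$, then all weights vanish by (\ref{eq:monotone}), so $\deg\gamma=0$ and $v'=D$. In either case Lemma \ref{lem:zero} applies.
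\end{proof}

\section{Canonical Heights}

Let $p$ be admissible. We normalise the Weil height over $\Fp(c)$ so that $c$ has height $1$. The polynomial $f$ has good reduction at all finite places. Let $\alpha$ have degree $d$ over $\Fp(c)$, and let $\alpha_1,\ldots,\alpha_d\in\Omega$ be the roots of its minimal polynomial $P$, with multiplicity. By the decomposition of $\hat h_f$ into local heights \cite{CS93}, we have $d\,\hat h_f(\alpha)\ge1$ if $\alpha$ is not integral over $\Fp[c]$. If $\alpha$ is integral, then
\begin{equation}\label{eq:height}
2d\,\hat h_f(\alpha)=\sum_{i=1}^dg(\alpha_i).
\end{equation}

We need a crude bound on how well $P$ can be imitated by preperiodic factors.

\begin{lem}\label{lem:order}
Assume that $\alpha$ is integral over $\Fp[c]$ and not preperiodic, and that $\deg\alpha_i\le1$ for all $i$. Consider a finite product $R=P^2\prod_{x\in J}(X-x)^{n_x}$ with $n_x\in\mathbb Z$, such that $R=1+O(X^{-D})$. Then
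\[D\le D_0:=d+d^2\,2^{1+dp^{d(d+1)}}.\]
\end{lem}
\begin{proof}
Set $n:=dp^{d(d+1)}$. At most $p^{d(d+1)}$ monic polynomials of degree $d$ over $\Fp[c]$ have all their roots in $\{\deg x\le1\}$. The $n+1$ points $\alpha,f(\alpha),\ldots,f^n(\alpha)$ are distinct. Considering their characteristic polynomials, we find a root $\beta$ of $P$ with $\deg f^n(\beta)>1$. So $g(\beta)>2^{-n}$. Let $m$ be minimal with $2^m\ge2^nd^2$. Then $\deg f^m(\beta)>d^2$.

Since $P\in\Fp[c,X]$ is not a $p$-th power, one of the derivations $\partial=\partial/\partial X$ and $\partial=\partial/\partial c$ satisfies $\partial P\ne0$. The polynomial $\partial P$ has degree less than $d$ in $X$. Hence $\prod_i(\partial P)(\alpha_i)$ is a non-zero element of $\Fp[c]$. Each factor has $\deg\le d$, so $\deg(\partial P)(\beta)\ge-d(d-1)$.

The derivation $\partial/\partial c$ extends continuously to $F$ and lowers $\deg$ by at least $2$. As $J\subset F$, we obtain
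\[\frac{\partial R}{R}=2\,\frac{\partial P}{P}+\sum_{x\in J}\frac{r_x}{X-x},\qquad\deg r_x\le0,\]
and this function is $O(X^{-D})$. Multiply it by the polynomial $G:=f^m\cdot P/(X-\beta)$, which has degree $2^m+d-1$. If $D>2^m+d$, the product is $O(X^{-2})$, so its finite residues sum to zero:
\[2f^m(\beta)\cdot(\partial P)(\beta)=-\sum_{x\in J}r_x\,G(x).\]
The left side has $\deg>d$, whereas $\deg G(x)\le d$ for all $x\in J$. This is absurd, so $D\le2^m+d\le D_0$.
\end{proof}

\begin{prop}\label{prop:universal}
There exists $C_3=C_3(p)>0$ such that every $\alpha$ of degree $d$ over $\Fp(c)$ which is not preperiodic for $f$ satisfies $d\,\hat h_f(\alpha)\ge C_3\,10^{-7\log^*d}$.
\end{prop}
\begin{proof}
We may assume that $\alpha$ is integral. By (\ref{eq:height}) we may also assume that $\deg\alpha_i\le1$ for all $i$. We start with
\[R:=P^2/(X^2-X+c)^d\in1+X^{-1}\Fp[c][[X^{-1}]].\]
For $k\ge0$ and $a\ge1$, consider the function
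\[T_{k,a}:=\frac{f^{k+a}-f^k}{f^{k+a}+f^k}=1-2X^{-2^k(2^a-1)}+\cdots.\]
It lies in the same group of power series. Its zeros and poles satisfy $f^{k+a+1}(x)=f^{k+1}(x)$, so they lie in $J$.

Write $R=1+\gamma X^{-D}+\cdots$ with $0\ne\gamma\in\Fp[c]$. If $\gamma\in\Fp^\times$ and $D=2^kq(2^a-1)$, we replace $R$ by $R\,T_{k,a}^{mq}$, where $2m\equiv\gamma$. This increases $D$. The new function is not $1$, since it vanishes at the $\alpha_i$. By Lemma \ref{lem:order}, repeating this step leads to a function $R$ with $D\le D_0$ to which the step no longer applies. This $R$ satisfies the hypothesis of Theorem \ref{thm:local}. Its divisor off $J$ is that of $P^2$, so (\ref{eq:height}) gives
\[4d\,\hat h_f(\alpha)=\sum_z|\ord_zR|\,g(z)\ge\kappa(D_0)/2.\]
Since $\log^*D_0\le\log^*d+O_p(1)$, Corollary \ref{cor:kappa} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
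As $p$ is odd, $\phi$ is conjugate over $K$ to $f=X^2+c$ for some $c\in K$. Since $\phi$ is not isotrivial, $c$ is transcendental over $\Fp$, and $K$ has finite degree $e$ over $\Fp(c)$. The Weil heights relative to $K$ and to $\Fp(c)$ are proportional. A point of degree $d$ over $K$ has degree at most $ed$ over $\Fp(c)$, and $\log^*(ed)\le\log^*d+O_e(1)$. So the theorem follows from Proposition \ref{prop:universal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:escape}]
By (\ref{eq:height}) and Proposition \ref{prop:universal}, some conjugate $\beta$ of $\alpha$ has $g(\beta)\ge2C_3\,d^{-1}10^{-7\log^*d}$. Since $10^7<2^{24}$, we have $2^ng(\beta)>1$ for some $n\le\log_2d+24\log^*d+O_p(1)$. Then $\deg f^n(\beta)>1=\frac12\deg c$.
\end{proof}

\end{document}
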